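# Almost optimal solvers for SDD and two-sparse linear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a real or complex $m\times n$ matrix with at most two nonzeros in each row, and let $A=B^*B$. We give an algorithm that, given $B$ and a vector $b$, returns with probability $3/4$ a vector $x$ with $\|x-A^+b\|_A\le\epsilon\|A^+b\|_A$. For every fixed $\gamma>0$ it runs in time
$$O\big(m(\log\log m)^{\gamma}\log(1/\epsilon)\big),$$
whatever the magnitudes of the entries and the condition number. When $m\ge n(\log\log m)^{180}$, the time drops to $O(m\log\log\log m+m\log(1/\epsilon))$. Symmetric diagonally dominant matrices are a special case, and for them the best published exponent of $\log\log n$ exceeds $12$. The solver alternates a reduction of the number of variables with a reduction of the number of rows.

## 1 Introduction

Spielman and Teng showed that symmetric diagonally dominant (SDD) linear systems can be solved in nearly-linear time [ST04]. Koutis, Miller and Peng [KMP10] reduced the time to $O(m\log^2 n\log(1/\epsilon))$, up to powers of $\log\log n$, for $n\times n$ matrices with $m$ nonzeros. Later work removed both logarithms and left a large power of $\log\log n$ [JS21].

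An SDD matrix can be written as $B^*B$, where each row of $B$ has either one nonzero or two nonzeros of equal absolute value. Several applications need more general rows. In generalized flow, and in linear programs with two variables per inequality, the two entries are unrelated [DS08, JKLS25]. In connection Laplacians they are complex [KLP+16]. The known solvers for these systems lose powers of $\log n$, and for unrelated entries they also depend on the condition number.

This paper gives one solver for all matrices $B$ with two nonzeros per row. Its overhead per digit of accuracy is smaller than any fixed power of $\log\log m$, and is constant once the system is slightly dense.

Section 2 fixes notation, Section 3 reviews earlier work, and Section 4 states the results. Section 5 analyzes the sampling step. Section 6 reduces the number of variables, and Sections 7 and 8 reduce the number of rows. Section 9 combines the two reductions. Pseudocode for the outer loop is in the Appendix.

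## 2 Preliminaries

As is usual for these solvers, we count exact real arithmetic operations, square roots and comparisons. Uniform and Gaussian samples take unit time. We work over $\mathbb C$; for real input, taking the real part of the output cannot increase its error. Logarithms are natural.

**Systems.** A *row* is a row vector $a$ with one or two nonzero entries $a(v)$. A *system* is a list of rows. The same letter denotes the list and the matrix $A=\sum_{a\in A}a^*a$, so that $\|x\|_A^2=\sum_{a\in A}|ax|^2$. We write $|A|$ for the number of rows, and we discard rows that become zero. Adding systems concatenates the lists. We write $A\approx_\delta A'$ if $e^{-\delta}A'\preceq A\preceq e^{\delta}A'$.

The *leverage* of $a$ in $H\succ0$ is
$$\tau_H(a)=aH^{-1}a^*=\max\{|ax|^2:\|x\|_H\le1\}.$$
The rows of $H$ itself have leverage at most 1, and their leverages sum to the number of variables. The Schur complement on a set $C$ of variables is defined by $\|y\|^2_{\mathrm{Sc}(A,C)}=\min\{\|x\|_A^2:x_C=y\}$. Its inverse is the $C\times C$ block of $A^{-1}$.

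**Null spaces and bases.** View the rows with two entries as edges, and take a spanning forest. Rescale the variables so that every forest row is a multiple of $x_u-x_v$. If the entries of every row in a component sum to zero, the constants on that component are null vectors. Otherwise its tree, together with one row of nonzero sum, is nonsingular. So in linear time we can find the null space and, when $A\succ0$, a basis among the rows.

For singular input, we project $b$ onto the range and fix one variable to zero in each singular component. From now on $A\succ0$.

**Solvers.** For a random matrix $E$, let $\langle E\rangle$ be the least $\epsilon$ such that $\mathbb E\|Ex\|^2$ and $\mathbb E\|E^*x\|^2$ are at most $\epsilon^2\|x\|^2$ for all $x$. This is a norm, and it is submultiplicative for independent factors. An *$\epsilon$-solver* for $A$ maps $b$ to $Zb$, where $Z$ is a random matrix independent of $b$ and
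$$\langle I-A^{1/2}ZA^{1/2}\rangle\le\epsilon .$$
A *call* is one use of a $\frac14$-solver, with fresh randomness.

**Lemma 2.1.**

(a) A $4^{-j}$-solver for $A$ can be built from $j$ calls and $j$ multiplications by $A$.

(b) Let $\tilde A$ be random, with $\tilde A\succeq\eta A$ always and $\mathbb E\|\tilde A^{-1}Ax-x\|_A^2\le\epsilon_1^2\|x\|_A^2$ for all $x$. Then an $\epsilon_2$-solver for $\tilde A$ is an $(\epsilon_1+\epsilon_2/\eta)$-solver for $A$.

(c) If $A^{-1}\approx_\delta Q+PS^{-1}P^*$ with $Q\succeq0$, and $Z$ is an $\epsilon$-solver for $S$, then $Q+PZP^*$ is an $(e^\delta-1+e^\delta\epsilon)$-solver for $A$.

*Proof.* For (a), iterate $x\leftarrow x+Z_i(b-Ax)$ from $x=0$. The error matrices multiply.

In (b) and (c), let $E$ be the error matrix of the inner solver. The new error matrix is the sum of $VEV^*$ and the Hermitian error made by an exact inner solver. In (b), $V=A^{1/2}\tilde A^{-1/2}$ and $\|V\|^2\le1/\eta$. In (c), $V=A^{1/2}PS^{-1/2}$ and $\|V\|^2\le e^\delta$. ∎

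We use constant-time lowest common ancestor (LCA) queries after linear preprocessing [HT84], and the following two results.

**Theorem 2.2** ([LPS15], [KLP+16, Appendix G]). Let $w_1,\dots,w_k>0$ and $0<\delta<1$. Let $K$ be the complete graph, or the complete bipartite graph between two given parts, with edge weights $w_iw_j$. In time $O(k\delta^{-4})$ one can find a weighted graph $K'$ on the same vertices with $O(k\delta^{-4})$ edges whose Laplacian satisfies $L_{K'}\approx_\delta L_K$. In the second case $K'$ is bipartite between the same parts.

**Theorem 2.3** ([Tro12]). Let $Y$ be a sum of independent positive semidefinite $n\times n$ matrices, each always $\preceq\beta\,\mathbb EY$, where $\mathbb EY\succ0$. Then $Y\succeq\frac12\mathbb EY$ with probability at least $1-ne^{-1/(8\beta)}$.

## 3 Prior work on SDD solvers and their generalizations

The solver of [KMP10] scales up a low-stretch tree, samples the other edges, eliminates vertices of degree one and two, and recurses. Up to powers of $\log\log n$, its overhead $\log^2n$ was lowered to $\log n$ in [KMP11], and to $\sqrt{\log n}$ by Cohen et al. [CKM+14]. The latter work introduced sampled preconditioners that are good only in expectation.

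The fastest published solver that we know of is due to Jambulapati and Sidford [JS21]. For any $\chi>0$ it takes time
$$O\big(m(\log\log n)^{6+2\sqrt{10}+\chi}\log(1/\epsilon)\big).$$
Koutis, Levin and Peng [KLP12] obtained linear time per digit for $m\ge n\log^{C}n$, with $C$ a constant, by refining a crude sparsifier. Jambulapati and Sidford ask whether time $O(m+n(\log\log n)^{O(1)})$ is possible.

Real matrices $B^TB$ with two nonzeros per row of $B$ are said to have *factor width two* [BCPT05]. Daitch and Spielman [DS08] solve such systems by finding a diagonal scaling that makes them SDD. Their running time has several factors of $\log n$ and a logarithm of the condition number. Later scaling algorithms [AJSS19, LST26], which do not need the factor, also depend on the condition number.

For Hermitian diagonally dominant matrices, Kyng et al. [KLP+16] spend $O(m\log n+n\log^{2+o(1)}n)$ time on preprocessing and $O(m+n\log^{1+o(1)}n)$ per digit. Their solver avoids low-stretch trees. It builds on the squaring identity of [PS14] and on the uniform sampling of [CLM+15].

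There is a limit to such generalizations. Kyng and Zhang [KZ17] reduce general linear systems with polynomially bounded entries and condition number to least squares problems with four nonzeros per row.

## 4 Our contribution

A sample of constant average degree is a good preconditioner for any fixed vector, but it can be far too weak in a few directions. An inexact recursive solve may put its error in exactly those directions. We control this error in three ways.

1. When eliminating variables, we add to the sample a small multiple of a randomly contracted copy of the system. The copy dominates the Schur complement in every direction and has no more rows than the input (Section 6).
2. Once the system is slightly dense, we find a small subsystem that dominates it up to a factor polynomial in the density and in $\log m$. This rests on a leverage test that takes constant time per row and errs with only polynomially small probability (Section 7).
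3. We then sample the system in slices whose weights decay doubly exponentially. The slices not yet sampled protect the current one (Section 8).

The results are as follows. In both, $B$ is an $m\times n$ matrix with at most two nonzeros per row, $m\ge n$, $A=B^*B$, and $0<\epsilon,\xi\le\frac12$.

**Theorem 4.1.** Fix $\gamma>0$. Given $B$ and $b$, a vector $x$ that satisfies $\|x-A^+b\|_A\le\epsilon\|A^+b\|_A$ with probability at least $1-\xi$ can be computed in time
$$O\big(m(\log\log m)^\gamma\log(1/(\epsilon\xi))\big).$$

**Theorem 4.2.** If $d=m/n\ge(\log\log m)^{180}$, the same can be done in time
$$O\left(m\,\log\Big(2+\frac{\log\log m}{\log d}\Big)\Big(\log\frac1\xi+\frac{\log(1/\epsilon)}{\log d}\Big)\right).$$

### 4.1 Implications

Let $A$ be SDD or Hermitian diagonally dominant. Take the row $\sqrt{|A_{uv}|}\,(x_u+A_{uv}x_v/|A_{uv}|)$ for each nonzero above the diagonal, and a one-entry row for each diagonal surplus. This gives $B$ in linear time, so both theorems apply. With $b=B^*f$, they also solve the least squares problem $\min\|Bx-f\|$.

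For constant $\xi$, the bound in Theorem 4.2 is at most $O(m\log\log\log m+m\log(1/\epsilon))$. This answers the question of [JS21] up to a factor $\log\log\log m$. If $d\ge\log^{c}m$ for a constant $c>0$, the bound becomes $O(m+m\log(1/\epsilon)/\log d)$.

## 5 Sparsification with one test vector

Leverages can be estimated by random projection [SS08]. For our purposes one projection is enough. Let $Z$ be a $\delta$-solver for $H$, with $\delta\le1$. A *$\delta$-test vector* for $H$ is $\phi=Z\sum_{a\in H}g_aa^*$, where the $g_a$ are independent standard complex Gaussians.

**Lemma 5.1.** For every nonzero row vector $a$, with $\tau=\tau_H(a)$, and every $u>0$,
$$\mathbb E|a\phi|^2\le4\tau,\qquad \Pr[|a\phi|^2<u\tau]\le4u+4\delta^2 .$$

*Proof.* Let $E=I-H^{1/2}ZH^{1/2}$. Given $Z$, the number $a\phi$ is a complex Gaussian of variance $\|(I-E^*)H^{-1/2}a^*\|^2$. This variance has mean at most $(1+\delta)^2\tau$. By Markov's inequality it is below $\tau/4$ with probability at most $4\delta^2$. Finally, a standard complex Gaussian $g$ satisfies $\Pr[|g|^2<z]\le z$. ∎

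> **Sample**
>
> *Input:* systems $R$ and $H\succ0$, reals $\Lambda\ge1$ and $0<\theta,p\le1$. *Output:* system $\tilde R$.
>
> 1. Draw a $\delta$-test vector $\phi$ for $H$, with $\delta^2=\theta p/(8\Lambda)$.
> 2. For each $a\in R$: if $|a\phi|^2\ge\theta p/8$, keep $a$. Otherwise keep $a/\sqrt p$ with probability $p$.

**Theorem 5.2.** If $\tau_H(a)\le\Lambda$ for all $a\in R$, then for every $x$,
$$\mathbb E\|(\tilde R-R)x\|_{H^{-1}}^2\le\theta\|x\|_R^2,\qquad \mathbb E|\tilde R|\le p|R|+\frac{32}{\theta p}\sum_{a\in R}\min(1,\tau_H(a)).$$
Sample makes $O(\log(8\Lambda/(\theta p)))$ calls on $H$.

*Proof.* Write $\tilde R=\sum s_aa^*a$. Given $\phi$, the $s_a$ are independent with mean 1. So the first expectation equals $\sum_a\mathbb E(s_a-1)^2\,\tau_H(a)\,|ax|^2$. By Lemma 5.1,
$$\mathbb E(s_a-1)^2\,\tau_H(a)\le\frac{\tau_H(a)}p\Pr\big[|a\phi|^2<\theta p/8\big]\le\frac{\theta p/2+4\delta^2\Lambda}p=\theta .$$
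The bound on $|\tilde R|$ follows from $\mathbb E|a\phi|^2\le4\tau_H(a)$ and Markov's inequality. ∎

We also need a form of the uniform sampling lemma of [CLM+15].

**Lemma 5.3.** Let $H_0\succ0$ have $n$ variables. Let $U$ contain each row of $R$ independently with probability $p$, and let $H=H_0+U$. Then
$$\mathbb E\sum_{a\in R}\min(1,\tau_H(a))\le\frac2p\,\mathbb E\sum_{a\in U}\tau_H(a)\le\frac{2n}p .$$

*Proof.* Let $H^a$ be $H$ with $a$ forced into $U$. Adding a row of leverage $\tau$ changes its leverage to $\tau/(1+\tau)$, so $\min(1,\tau_H(a))\le2\tau_{H^a}(a)$. The system $H^a$ is distributed as $H$ conditioned on $a\in U$. Sum over $a$. ∎

## 6 Reducing the number of variables

The first lemma adapts the vertex sparsification of [KLP+16]. We replace diagonal dominance by a condition that is invariant under rescaling the variables.

A *substitution* onto $C$ is a linear map $X$ that extends $x_C$ by setting each other variable to a multiple of one variable of $C$, or to zero. The matrix $X^*AX$ is a system with at most $|A|$ rows.

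**Lemma 6.1.** Let $A\succ0$ have $n\ge1$ variables and $m$ rows, and let $0<\delta\le\frac14$. For some $\beta=\exp(O(\log^2(1/\delta)))$, we can find the following in expected time $\beta m$:

- a set $C$ of at most $15n/16$ variables;
- a system $S\approx_\delta\mathrm{Sc}(A,C)$ with at most $\beta m$ rows;
- matrices $P$ and $Q\succeq0$ with $A^{-1}\approx_\delta Q+PS^{-1}P^*$, such that $P,P^*,Q$ can be applied in time $\beta m$;
- a distribution on substitutions $X$ onto $C$, samplable in time $O(m)$, with $\mathbb E\,X^*AX\preceq4\,\mathrm{Sc}(A,C)$.

*Proof.* The *mass* of a row $a$ at $v$ is $|a(v)|^2$. Given a set $F$ of variables, a row is *inner* if it has two entries in $F$, and *outer* otherwise. For $v\in F$, let $I_v$ and $O_v$ be the total inner and outer mass at $v$. Call $F$ *$\rho$-weak* if $I_v\le\rho O_v$ for all $v\in F$.

Let $C$ be the complement of $F$. For an outer row $a$ at $v$ we write $|ax|^2=w_a|x_v-y_a|^2$. Here $w_a$ is its mass at $v$, and $y_a$ is zero or a multiple of a variable of $C$.

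*Choosing $F$.* Mark each variable with probability $1/4$. Let $F$ consist of the marked variables that have at most half of their mass on rows shared with other marked variables. Then $F$ is 1-weak, and $\mathbb E|F|\ge n/8$ by Markov's inequality. We repeat until $|F|\ge n/16$, which takes $O(1)$ expected trials.

*The substitution.* For each $v\in F$, choose an outer row $a$ at $v$ with probability $w_a/O_v$, and set $x_v=y_a$. Let $x$ be the extension of $x_C$ of least energy, and let $z=Xx_C-x$. The vector $z$ is supported on $F$, so it is $A$-orthogonal to $x$, and
$$\mathbb E\|z\|_A^2\le\sum_{v\in F}(O_v+2I_v)\,\mathbb E|z_v|^2\le3\sum_{v\in F}\ \sum_{a\text{ outer at }v}w_a|y_a-x_v|^2\le3\|x\|_A^2 .$$
This proves the last item.

We obtain $S$ by a sequence of three kinds of moves. Each move takes a system $A'$ to a system $A''$ with $A'^{-1}\approx Q+PA''^{-1}P^*$, and changes the Schur complement on $C$ by at most the same factor. These relations compose, and their errors add. A spectral approximation is such a move, with $P=I$ and $Q=0$.

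*Star elimination.* Suppose a set of variables has no inner rows. For $v$ in the set, let $\bar y_v=\sum_aw_ay_a/O_v$. Then
$$\sum_aw_a|x_v-y_a|^2=O_v|x_v-\bar y_v|^2+\sum_{\{a,a'\}}\frac{w_aw_{a'}}{O_v}|y_a-y_{a'}|^2 .$$
So the set can be eliminated exactly, with $Q=\mathrm{diag}(1/O_v)$ on the set and with $P$ assigning $x_v=\bar y_v$. The last sum is the Laplacian form of a complete product graph evaluated at $y$, and each of its edges is a row. We never form this graph. We replace it by the sparse graph of Theorem 2.2, with error $\delta'$.

*Doubling.* Make a copy $F'$ of $F$, and build a system $\hat A$ as follows. Each outer row appears once on $F\cup C$ and once on $F'\cup C$. Each inner row $\alpha x_u+\alpha'x_v$ gives the two rows $\alpha x_u+\alpha'x_{v'}$ and $\alpha x_{u'}+\alpha'x_v$. All rows are divided by $\sqrt2$.

The form $\hat A$ is invariant under exchanging $F$ and $F'$. It equals $A$ on symmetric vectors, and it is positive on antisymmetric ones because every $O_v>0$. Hence $\mathrm{Sc}(\hat A,C)=\mathrm{Sc}(A,C)$. Also $A^{-1}=P\hat A^{-1}P^*$, where $P$ averages the two copies.

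No row has two entries in $F'$, so we eliminate $F'$ by stars. At $v'$, call a row *type 1* if it came from an inner row, and *type 2* otherwise. We apply Theorem 2.2 separately to the pairs of types 1–1, 1–2 and 2–2. Only 1–1 pairs create inner rows.

Suppose $F$ was $\rho$-weak with $\rho\le1$. In the sparsified 1–1 graph, a row of mass $w_a$ at $v'$ has weighted degree at most
$$e^{\delta'}w_a\frac{I_v}{I_v+O_v}\le\frac23w_a .$$
So the new inner mass at each $u\in F$ is at most $\frac23\cdot I_u/2$. The new outer mass is at least $O_u/2$. Thus $F$ is now $\frac23\rho$-weak. After $h=O(\log(1/\delta))$ doublings we have $\rho\le\delta^2/50$.

*Removing the inner rows.* For each $v\in F$, partition $[0,I_v]$ in two ways. The first partition has one interval per inner row at $v$, of length equal to its mass. The second has one interval per outer row at $v$, of length proportional to its mass.

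Cut each inner row $a$ into pieces $\sqrt{\lambda_i}\,a$ with $\sum\lambda_i=1$, so that at each of its two ends every piece lies over a single outer row. This needs at most one cut per outer row. From each piece, subtract the multiples of these two outer rows that cancel its entries in $F$.

The squared multipliers of an outer row at $v$ sum to $I_v/O_v\le\rho$. So the vector of row values changes by at most $\sqrt{2\rho}\le\delta/5$ times its norm. The new system is therefore within $e^{\pm\delta/2}$ of the old one. It has no inner rows, and a last star elimination gives $S$.

With $\delta'=\delta/(2h+2)$, the total error is at most $\delta$. Each of the $h+1$ stages multiplies the number of rows by $O(\delta'^{-4})$, which gives $\beta$. ∎

Repeating the lemma multiplies the number of rows by a large constant. We sample them back down and use the substitutions to protect the sample. The parameter $r$ below is a constant.

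> **ReduceVariables**
>
> *Input:* system $A$, vector $b$. *Output:* approximation to $A^{-1}b$.
>
> 1. Apply Lemma 6.1 $r$ times with $\delta=1/(20r)$, stopping early if no variables remain. This gives $A=A_0,A_1,\dots,A_r=S$ and composed matrices $P,Q$.
> 2. Draw the substitutions $X_1,\dots,X_r$ independently. Let $X=X_1\cdots X_r$ and $M=e^{1/20}X^*AX$.
> 3. Let $\eta=4^{-r}/800$, $\theta=\eta^2/400$ and $p=\beta^{-r}$.
> 4. Let $\tilde R=\mathrm{Sample}(S,M,1,\theta,p)$ and $\tilde S=\tilde R+\eta M$.
> 5. Return $(Q+PZP^*)b$, where $Z$ is an $(\eta/20)$-solver for $\tilde S$.

**Theorem 6.2.** Let $r\ge2$ and $\lambda=(15/16)^r$. ReduceVariables is a $\frac14$-solver. It makes at most $\nu=O(r\log^2r)$ calls, each on a system with at most $\lambda n$ variables and at most $2m+c_0\lambda n$ rows in expectation. Its other work takes expected time $c_1m$. Here $c_0$ and $c_1$ depend only on $r$.

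*Proof.* Condition on step 1, and let $C$ be the variable set of $S$. Since $X$ extends $x_C$, we have $X^*AX\succeq\mathrm{Sc}(A,C)\succeq e^{-1/20}S$. Since $\mathbb E\,X_i^*A_{i-1}X_i\preceq4e^\delta A_i$ for each $i$, we obtain
$$M\succeq S\ \text{ always},\qquad\mathbb EM\preceq2\cdot4^rS .$$
In particular, the rows of $S$ have leverage at most 1 in $M$, and these leverages sum to at most $|C|$. We have $|M|\le m$ and $p|S|\le m$. Theorem 5.2 now gives the size bound with $c_0=32/(\theta p)$. The number of calls is $O(\log(1/(\theta p)))=O(r\log^2r)$.

Fix $x$, and let $S_1=S+\eta M$ and $x_1=S_1^{-1}Sx$. Then $x-x_1=\eta S_1^{-1}Mx$, so
$$\mathbb E\|x-x_1\|_S^2\le\mathbb E\|\eta Mx\|_{S_1^{-1}}^2\le\eta\,\mathbb E\|x\|_M^2\le\|x\|_S^2/400 .$$
Next, $\tilde S^{-1}Sx-x_1=\tilde S^{-1}(S-\tilde R)x_1$. We use $S\preceq M\preceq\tilde S/\eta$ and $\|x_1\|_S\le\|x\|_S$, and apply Theorem 5.2 given $M$:
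$$\mathbb E\|\tilde S^{-1}Sx-x_1\|_S^2\le\eta^{-2}\,\mathbb E\|(S-\tilde R)x_1\|_{M^{-1}}^2\le\|x\|_S^2/400 .$$
By Lemma 2.1(b), $Z$ is a $\frac3{20}$-solver for $S$. By Lemma 2.1(c) with $\delta=1/20$, the error for $A$ is below $\frac14$. ∎

## 7 A crude sparsifier

Let $N$ be the number of rows of the original input, or a sufficiently large constant if that is larger. Put $J=\log\log N$ and $D=J^{180}$. In this section and the next, $A\succ0$ has $n$ variables, $1\le n\le N$, and $m\ge Dn$ rows. We set
$$k=(m/n)^{1/6}\ge J^{30},\quad\Gamma=(k\log N)^4,\quad\ell=\lceil\log_{4/3}\Gamma^2\rceil,\quad\sigma=9^\ell,\quad\kappa=\sigma\Gamma .$$

**Theorem 7.1.** The algorithm CrudeSparsify below returns a sublist $H\succ0$ of $A$ such that:

- $\mathbb E|H|=O(m/k)$ and $\mathbb E\sum_{a\in A\setminus H}\min(1,\tau_H(a))\le2nk$;
- $A\preceq\Lambda H$ with probability at least $1-2m/N^3$, for an explicit $\Lambda=\Gamma^{O(1)}$.

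It takes expected time $O(m)$, plus $O(\log N+\log k)$ calls on a system with at most $n$ variables and $O(m/\Gamma)$ rows in expectation.

The proof uses three lemmas. The first finds a replacement for a low-stretch tree by Gaussian elimination with partial pivoting. Its counting argument is the one used by Clarkson [Cla95] and by Karger, Klein and Tarjan [KKT95].

**Lemma 7.2.** In expected time $O(m)$ we can find rows $T\subseteq A$ and a set $W$ of variables, called *roots*, such that the columns of $T$ outside $W$ form a square nonsingular matrix. Write each row uniquely as
$$a=\sum_{t\in T}\alpha_tt+a',\qquad a'\text{ supported on }W,$$
and let $\mathrm{st}(a)=\sum|\alpha_t|^2$. Call $a$ *short* if $\mathrm{st}(a)\le\sigma$. Then:

(a) $\mathbb E|W|\le n/\Gamma^2$.

(b) The expected number of rows that are not short is at most $4nk$.

(c) Each $a'$ has at most two entries, and $a'$ and $\mathrm{st}(a)$ can be computed in time $O(1)$.

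*Proof.* Take a basis of $A$, together with a sample $U$ of the other rows at rate $1/k$. Run $\ell$ rounds of elimination on these rows.

In each round, every remaining variable flips a coin. It also *picks* the current row with the largest entry in its column, breaking ties by original index. A variable is eliminated if its coin shows heads and its picked row contains no other variable with heads. That row becomes its pivot. We subtract multiples of the pivots from the other rows to clear the eliminated columns, and then set the pivots aside.

The current rows still have at most two entries, and they form a nonsingular system on the remaining variables. Let $T$ consist of the original rows that became pivots, and let $W$ be the variables left at the end. The modified pivots are triangular on the eliminated columns, which gives the nonsingularity claim. The time is $O(\ell(n+m/k))=O(m)$.

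In each round a variable is eliminated with probability at least $1/4$. This proves (a), and shows that the expected total number of picks is at most $4n$.

Each round subtracts at most two pivots from a row, with multipliers of modulus at most 1. So every row that takes part has $\sum|\alpha_t|\le3^\ell$ and is short. Now consider a row $a$ that would never be picked if it were added to $U$. Adding it changes no pick, so $a$ is short too. The probability that $a$ is picked in the run on $U\cup\{a\}$ is $k$ times the probability that $a$ lies in $U$ and is picked. Summing over $a$ proves (b).

For (c), consider the graph of $T$. By nonsingularity, each component has as many rows as non-root variables. So it is either a tree with exactly one root, or a rootless component consisting of a tree and one extra row. Give each rootless tree an arbitrary top vertex, and use the root as the top of each other tree. Rescale the variables so that each tree row is $\omega_t(x_v-x_{\mathrm{parent}(v)})$.

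In a rootless component the entries of the extra row have nonzero sum. First subtract from $a$ the multiples of extra rows that make its entries sum to zero in each such component. The resulting vector $\hat a$ has $O(1)$ entries. Its coefficient on a tree row $t$ is the sum of its entries below $t$, divided by $\omega_t$. The squared moduli of these coefficients sum to
$$\sum_{u,v\text{ in one tree}}\hat a(u)\overline{\hat a(v)}\,h(\mathrm{lca}(u,v)),$$
where $h(v)$ is the sum of $|\omega_t|^{-2}$ on the path from $v$ to the top. The entry of $a'$ at a root is the sum of the entries of $a$ in its tree. ∎

Choose $|W|$ rows $B_1\subseteq A$ whose images $a'$ form a basis on $W$. Let $U_1$ contain each short row outside $T\cup B_1$ with probability $1/\Gamma$, and put $H_1=T+B_1+U_1\succ0$. By Cauchy–Schwarz,
$$\tau_{H_1}(a-a')\le\mathrm{st}(a).\tag{1}$$
The next lemma uses the scaled-up tree and the greedy elimination of [ST04, KMP10].

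**Lemma 7.3.** The expected number of short rows with $\tau_{H_1}(a)>\kappa$ is at most $4m/\Gamma$. In time $O(m)$ we can compute the Schur complement $H_2$ of $H_1$ on a superset of $W$, with $\mathbb E|H_2|=O(m/\Gamma)$.

*Proof.* Let $H'=\kappa T+B_1+U_1$, so that $\tau_{H_1}\le\kappa\tau_{H'}$. Split the space into $\{x:x_W=0\}$ and its $H'$-orthogonal complement. Each leverage in $H'$ is the sum of a contribution from each subspace.

The first subspace contributes at most $\mathrm{st}(a)/\kappa\le1/\Gamma$ for a short row. The second has dimension $|W|$, so it contributes at most $|W|$ in total over the rows of $U_1$. Rows of $T\cup B_1$ have leverage at most 1 in $H_1$. By Lemma 5.3, the expected number of other short rows with $\tau_{H'}(a)>1$ is at most
$$2\Gamma\big(\mathbb E|W|+m/\Gamma^2\big)\le4m/\Gamma .$$

To get $H_2$, repeatedly eliminate a non-root variable that occurs in at most two rows. Each step takes constant time and reduces the number of rows by at least one. Suppose $u$ non-roots remain, and let $z=|B_1|+|U_1|$. Then $|H_2|\le u+z$ and $3u\le2|H_2|$. Hence $|H_2|\le3z$. ∎

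Note that $\tau_{H_2}(a')=\tau_{H_1}(a')$. We can afford $O(\log N)$ test vectors for $H_2$, but we cannot afford to evaluate all of them on every row. The next lemma avoids this.

**Lemma 7.4.** With $O(\log N+\log k)$ calls on $H_2$ and $O(m)$ expected time, we can accept or reject each of the $m$ images $a'$ so that:

(a) With probability at least $1-m/N^3$, every accepted image has $\tau_{H_2}(a')\le32\kappa\Gamma^{10}$.

(b) Each image with $\tau_{H_2}(a')\le4\kappa$ is rejected with probability $O(1/\Gamma)$.

*Proof.* Zero images are accepted. Draw a $\Gamma^{-1/2}$-test vector $\phi_0$ for $H_2$, and $\frac14$-test vectors $\phi_1,\dots,\phi_q$, where $q=\lceil4\log N\rceil$. Give each root $v$ with $\phi_0(v)\ne0$ the label
$$y_v=\big(\phi_i(v)/\phi_0(v)\big)_{i=1}^q\in\mathbb C^q .$$
Reject any image that meets a root without a label. For $a'=\alpha x_u+\alpha'x_v$ we have
$$a'\phi_i=(a'\phi_0)\,y_v(i)+\alpha\phi_0(u)\big(y_u(i)-y_v(i)\big).\tag{2}$$
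For an image with one entry, take $u=v$ and $\alpha=0$.

We build a tree on the labels, viewed as points of $\mathbb R^{2q}$. At each node, take the coordinate in which its points have the largest extent. Cut at a uniformly random point of the middle third of that extent, and recurse on both sides. A node of extent zero is a leaf.

As in [CK95], keep the points sorted in every coordinate, find the smaller side by scanning from both ends, and move only that side. With balanced search trees this takes time $O(q|W|\log^2N)$, which is $O(n)$ in expectation.

Let $\Delta(u,v)$ be twice the largest extent at the LCA of $u$ and $v$, and let $\rho=\|y_u-y_v\|_\infty$. Then $\Delta(u,v)\ge\rho$. A node of extent $z$ separates $u$ from $v$ with probability at most $3\rho/z$. Along a path, the extents at successive cuts in one coordinate shrink by a factor of at most $2/3$. Summing $2q$ geometric series gives
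$$\Pr[\Delta(u,v)>\Gamma^2\rho]\le36q/\Gamma^2.\tag{3}$$

We accept $a'$ if
$$|a'\phi_0|\,\|y_v\|_\infty+|\alpha\phi_0(u)|\,\Delta(u,v)\le\sqrt\kappa\,\Gamma^5 .\tag{4}$$
This takes constant time, with the norms $\|y_v\|_\infty$ precomputed.

By (2), an accepted image has $|a'\phi_i|^2\le\kappa\Gamma^{10}$ for all $i\ge1$. By Lemma 5.1, each $i\ge1$ independently satisfies $|a'\phi_i|^2\ge\tau_{H_2}(a')/32$ with probability at least $5/8$. Since $(3/8)^q\le N^{-3}$, part (a) follows.

For (b), let $\tau_w$ be the leverage in $H_2$ of the unit vector at $w$. By Lemma 5.1, Markov's inequality and (3), all of the following hold except with probability $O(1/\Gamma)$:

- $|a'\phi_i|^2\le\kappa\Gamma^2$ for all $0\le i\le q$;
- $|\phi_i(v)|^2\le\Gamma^2\tau_v$ for all $1\le i\le q$;
- $|\phi_0(w)|^2\ge\tau_w/\Gamma$ for $w=u,v$;
- $\Delta(u,v)\le\Gamma^2\rho$.

In that case $\|y_v\|_\infty\le\Gamma^{3/2}$, and (2) gives $|\alpha\phi_0(u)|\rho\le2\sqrt\kappa\,\Gamma^{5/2}$. The left side of (4) is then at most $3\sqrt\kappa\,\Gamma^{9/2}$, so $a'$ is accepted. ∎

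> **CrudeSparsify**
>
> *Input:* system $A$. *Output:* sublist $H$.
>
> 1. Compute $T,W,H_1,H_2$ and run the test of Lemma 7.4.
> 2. Let $R_0$ be the short rows outside $H_1$ whose images are accepted.
> 3. Let $U_2$ contain each row of $R_0$ with probability $1/k$.
> 4. Return $H=(A\setminus R_0)+U_2$.

*Proof of Theorem 7.1.* By (1), a short row with $\tau_{H_1}(a)\le\kappa$ has $\tau_{H_2}(a')\le2\kappa+2\sigma\le4\kappa$. The three lemmas therefore give
$$\mathbb E|H|=O(nk+m/\Gamma+m/k)=O(m/k).$$
The bound on the leverages is Lemma 5.3.

Suppose the event in Lemma 7.4(a) holds. By (1), every $a\in R_0$ has $\tau_{H_1}(a)\le\Lambda_0:=66\kappa\Gamma^{10}$. Put $\omega=24\Lambda_0\log N$ and $Y=\omega H_1+U_2$, so that $\mathbb EY=\omega H_1+R_0/k$.

Each random summand of $Y$ is $\preceq\Lambda_0H_1\preceq(\Lambda_0/\omega)\mathbb EY$. The fixed summand can be split into equal pieces that obey the same bound. By Theorem 2.3, except with probability $n/N^3$,
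$$R_0\preceq2kY\preceq2k\omega H .$$
So we may take $\Lambda=1+2k\omega$. ∎

## 8 Reducing the number of rows

We now turn the crude sparsifier into an accurate preconditioner. Let $\eta_j=k^{1-2^j}$, and let $s$ be the least index with $\eta_s\le1/\Lambda$. Since $\log\Lambda=O(\log k+J)$,
$$s=O\big(\log(2+J/\log k)\big).\tag{5}$$
Define weights $w_j=\eta_j-\eta_{j+1}$ for $0\le j<s-1$, and $w_{s-1}=\eta_{s-1}$. They sum to 1.

> **ReduceRows**
>
> *Input:* system $A$ with $m\ge Dn$, vector $b$. *Output:* approximation to $A^{-1}b$.
>
> 1. Let $H=\mathrm{CrudeSparsify}(A)$ and $R=A\setminus H$.
> 2. For $0\le j<s$, independently let $\tilde R_j=\mathrm{Sample}(R,H,\Lambda,k^{-3},1/k)$.
> 3. Let $\tilde A=H+\sum_jw_j\tilde R_j$.
> 4. Return $Zb$, where $Z$ is a $(k^{-1/2}/\Lambda)$-solver for $\tilde A$.

We say that ReduceRows *fails* if $A\not\preceq\Lambda H$. It is convenient to analyze an *ideal* version, which on failure returns $A^{-1}b$ exactly and at no cost. Section 9 returns to the real algorithm.

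**Theorem 8.1.** Ideal ReduceRows is a $2k^{-1/2}$-solver. Besides CrudeSparsify, it takes expected time $O(sm)$ and makes $O(k^{0.1})$ calls on systems with $n$ variables and $O(mk^{-0.9})$ rows in expectation.

*Proof.* By Theorems 5.2 and 7.1, $\mathbb E|\tilde R_j|\le m/k+64nk^5=65m/k$. There are $O(s\log\Lambda)$ calls, each on a system of expected size $O(sm/k)$. The stated costs follow from (5) and $J\le k^{1/30}$.

Condition on an $H$ with $A\preceq\Lambda H$. Then every row of $R$ has leverage at most $\Lambda$ in $H$. Define
$$A_j=H+\sum_{i<j}w_i\tilde R_i+\sum_{i\ge j}w_iR ,$$
so that $A_0=A$ and $A_s=\tilde A$. We have $A_j\succeq H$ and $A_j\succeq\eta_jA$ for every $j$. For $j<s$ the second inequality holds because $\sum_{i\ge j}w_i=\eta_j$. For $j=s$ it holds because $\eta_s\le1/\Lambda$.

Fix $x$ with $\|x\|_A=1$, and let $x_j=A_j^{-1}Ax$. Then
$$x_{j+1}-x_j=w_jA_{j+1}^{-1}(R-\tilde R_j)x_j ,$$
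and therefore
$$\|x_{j+1}-x_j\|_A^2\le\frac{\eta_j^2}{\eta_{j+1}}\|(R-\tilde R_j)x_j\|_{H^{-1}}^2=k\,\|(R-\tilde R_j)x_j\|_{H^{-1}}^2 .$$
Given $H$, the sample $\tilde R_j$ is independent of $x_j$. So Theorem 5.2 gives $\mathbb E\|x_{j+1}-x_j\|_A^2\le k^{-2}\,\mathbb E\|x_j\|_A^2$. By Minkowski's inequality and induction,
$$\big(\mathbb E\|x_s-x\|_A^2\big)^{1/2}\le(1+1/k)^s-1\le k^{-1/2}.$$
Now apply Lemma 2.1(b) with $\eta=1/\Lambda$. ∎

## 9 Solving using the two reductions

The solver consists of two mutually recursive routines.

> **Solve**$(A,b)$: if $A$ has no variables, return. Otherwise run ReduceVariables, answering each of its calls with Dispatch.
>
> **Dispatch**$(A,b)$: if $n\ge1$ and $m\ge Dn$, run ReduceRows, answering each of its calls with Solve. Otherwise run Solve.

Solve leads only to calls with fewer variables, so the recursion terminates. By induction, the ideal versions of both routines are $\frac14$-solvers.

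Fix $0<\gamma\le\frac12$. Choose $r$ so large that $4\nu\lambda^\gamma\le1$ in Theorem 6.2. This is possible because $\nu$ grows polynomially in $r$, while $\lambda$ decays exponentially. Constants below may depend on $\gamma$, and $N$ is large enough that $c_0\le D$.

**Lemma 9.1.** For a system with $n\le N$ variables and $m$ rows, put
$$\mu=m+c_0n,\qquad G=\mu^{1-\gamma}(2Dn)^\gamma .$$
There is an $\alpha=O(\log J)$ such that, for $n\ge1$, the ideal routines have the following expected running times:

(a) Solve takes at most $\alpha(\mu+G)$.

(b) ReduceRows takes $O(sm+\alpha mk^{-1/3})$.

(c) Dispatch takes at most $\alpha(\mu/(8\nu)+2G)$.

*Proof.* We use induction on $n$, proving (a), (b) and (c) in this order. Note that $G$ is concave in $\mu$, so Jensen's inequality applies to calls of random size.

(a) Each call has at most $\lambda n$ variables, and its value of $\mu$ has mean at most $2\mu$. Calls with no variables are counted in $c_1m$. By (c), the total time is at most
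$$c_1m+\nu\alpha\Big(\frac{2\mu}{8\nu}+4\lambda^\gamma G\Big)\le\alpha(\mu+G),$$
provided $\alpha\ge2c_1$.

(b) Here $Dn\le m$. By (a), a call with at most $n$ variables and $\mathbb E\mu=O(m/z)$, where $z\ge1$, costs $O(\alpha mz^{-1/2})$.

The $O(k^{0.1})$ calls of Theorem 8.1 have $z=k^{0.9}$, since $n=m/k^6$. The $O(\log N+\log k)$ calls of Theorem 7.1 have $z=\Gamma$, since a nonsingular system has no more variables than rows. Together they cost $O(\alpha mk^{-1/3})$.

(c) If $m<Dn$, then $\mu\le G$ and the claim follows from (a). Otherwise use (b). We have $s=O(\log J)$, so the first term is at most $\alpha m/(16\nu)$ when $\alpha$ is a large enough multiple of $\log J$. Since $k\ge J^{30}$, the second term is at most $\alpha m/(16\nu)$ for large $N$. ∎

*Proof of Theorems 4.1 and 4.2.* For Theorem 4.1 we use Solve, with error $\epsilon_0=\frac14$. Its ideal version takes expected time $O(mJ^{180\gamma}\log J)$. Running it with $\gamma/181$ in place of $\gamma$ makes this $O(mJ^\gamma)$.

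For Theorem 4.2 we use ReduceRows, with $\gamma=\frac12$ and error $\epsilon_0=2d^{-1/12}$. Its ideal version takes expected time $O(sm)$, because $\alpha=O(k^{1/3})$. Equation (5) bounds $s$.

In either case, let $\mathcal T$ be the bound on the expected time. An invocation of ReduceRows on $m'$ rows spends at least $m'$ time and fails with probability at most $2m'/N^3$. So the ideal execution contains a failure with probability at most $2\mathcal T/N^3\le1/20$. Until the first failure, the real and ideal executions coincide.

Define a *trial* to be a run of the real algorithm, stopped with output zero after time $20\mathcal T$. By Markov's inequality, a trial has relative error at most $2\epsilon_0$ with probability at least $1-\frac14-\frac1{20}-\frac1{20}>\frac12$.

Starting from $x=0$, we repeatedly run a trial on the residual $b-Ax$ and do an exact line search along its output. The error $\|x-A^{-1}b\|_A$ never increases. In each round, with conditional probability at least $\frac12$, it shrinks by the factor $2\epsilon_0$. By a Chernoff bound,
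$$O\left(\log\frac1\xi+\frac{\log(1/\epsilon)}{\log(1/(2\epsilon_0))}\right)$$
rounds suffice with probability $1-\xi$. This gives both time bounds. ∎

## 10 Comments / Extensions

The natural target is time $O(m\log(1/\epsilon))$ for every matrix with two nonzeros per row. We do not reach it in all ranges. For constant failure probability, Theorem 4.2 attains it when $m\ge n(\log\log m)^{180}$ and $\epsilon\le1/\log\log m$. It also attains it for every $\epsilon$ when $m\ge n\log^cm$.

For sparser systems the factor $(\log\log m)^\gamma$ remains. It arises because every recursive call carries the $m$ rows of the protecting system $M$, until the density reaches $D$ and ReduceRows takes over. A linear-time version of Theorem 7.1 with $\Lambda$ depending only on $k$ would allow $D$ to be a constant.

The algorithm is Monte Carlo, its analysis assumes exact arithmetic, and its constants are large. Outside the diagonally dominant case it needs the factor $B$, which the applications in Section 1 supply.

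## Appendix: The complete solver

> **TwoSparseSolve**
>
> *Input:* matrix $B$, vector $b$, error $\epsilon$, failure probability $\xi$. *Output:* approximation to $(B^*B)^+b$.
>
> 1. Remove the null space as in Section 2, obtaining $A\succ0$. Set $x=0$.
> 2. Repeat for the number of rounds given in Section 9:
>    - Let $z=b-Ax$.
>    - Let $y=\mathrm{Dispatch}(A,z)$, or $y=0$ if the time limit $20\mathcal T$ is reached.
>    - If $y\ne0$, set $x\leftarrow x+\dfrac{y^*z}{y^*Ay}\,y$.
> 3. Return $x$, with zeros in the variables fixed in step 1.
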